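\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\swapnumbers
\newtheorem{definition}{Definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pr}{\operatorname{pr}}

\title[Hodge decomposition]{The $L^p$ Hodge Decomposition on Nilpotent Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hodge projections and the Riesz transforms on differential forms are known
to be bounded on $L^p$, $1<p<\infty$, on the Heisenberg group with a
$U(n)$-invariant metric. We show that this is false for nilpotent Lie groups in
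general. On a two-step group of dimension seven the closed $2$-forms are not even
complemented in $L^p$ unless $p=2$. For stratified groups we give an algebraic
necessary condition. From the inverse-closedness of an algebra of singular
integrals we derive a sufficient condition, valid for every left-invariant
metric. Among the groups of Heisenberg type with centre of dimension at most
three, the $L^p$ Hodge decomposition holds in all degrees exactly for the real,
complex and quaternionic Heisenberg groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A complete Riemannian manifold admits the \textit{$L^p$ Hodge decomposition} in
degree $k$ when the orthogonal projection $P_k$ onto the closure of the exact
$k$-forms is bounded in the $L^p$ norm. Every $k$-form in $L^p$ is then the sum of
a closed and a coclosed form in $L^p$. The problem of finding the manifolds with
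this property, or with bounded Riesz transforms $d\Delta^{-1/2}$, goes back to
Strichartz \cite{str} in 1983. Bakry \cite{bakry} obtained a positive answer when
the Weitzenb\"ock curvature is nonnegative. For manifolds with ends see
Devyver--Kr\"oncke \cite{dk} and He--Sikora \cite{hs}.

Nilpotent Lie groups with left-invariant metrics are not covered by these
results. For functions the problem is solved: by Alexopoulos \cite{alex}, the
Riesz transform is bounded on every group of polynomial growth, and hence so is
$P_1$. For forms of higher degree, M\"uller, Peloso and Ricci \cite{mpr1,mpr}
treated the Heisenberg group with a $U(n)$-invariant metric, by decomposing the
Hodge Laplacian explicitly into scalar operators. On general graded groups Rumin
\cite{rumin} reduced the de Rham complex to a smaller one, and Pansu and Rumin
\cite{pr} used it to solve $d\alpha=\omega$ with estimates from $L^p$ to $L^q$. To
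our knowledge it has remained open whether the $L^p$ Hodge decomposition holds on
all nilpotent groups, or even on all groups of Heisenberg type.

We answer both questions in the negative. The smallest of our examples is the
group $\mathbb S$ of dimension seven whose Lie algebra has the nonzero brackets
\[
[X_i,Y_j]=Z_{ij},\qquad Z_{12}=Z_{21},\qquad i,j\in\{1,2\}.
\]
For $p\ne2$ there is no bounded projection at all onto the closed $2$-forms in
$L^p(\mathbb S)$. In the positive direction we extend the $L^p$ bounds of
\cite{mpr} for Riesz transforms to all left-invariant metrics and, in suitable
degrees, to many other groups. We also decide the problem for every group of
Heisenberg type with centre of dimension at most three. The precise statements are
in Section \ref{results}.

It helps to look at $\RR^N$ first. There $P_k$ is the Fourier multiplier which
projects onto $\xi\wedge\Lambda^{k-1}$. This subspace depends smoothly on the
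direction of $\xi$ and not on its length, so $P_k$ is a Calder\'on--Zygmund
operator. On a nonabelian group $d$ has a term of order zero, and $P_k$ is no
longer homogeneous.

Our approach comes from K\k{e}pa's proof \cite{kepa} that flag kernels on the
Heisenberg group form an inverse-closed algebra. Its principle is that an inverse
need not be computed. It is enough to control it on $L^2$, uniformly over the
Schr\"odinger representations, and the kernel estimates follow. We write $P_k$ as
an explicit oblique projection times an inverse, by the formula of Kerzman and
Stein \cite{ks}. On the complex and quaternionic Heisenberg groups the oblique
projection itself comes from a uniform inversion in the Schr\"odinger
representations. To pass from $L^2$ to kernels we use the inverse-closedness
theorem of G{\l}owacki \cite{glo}, which extends that of Christ and Geller
\cite{cg} and is available on every homogeneous group.

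For the negative results we read the principle backwards. A bounded projection
on the group gives uniformly bounded multipliers in the rescaled one-dimensional
representations. If their ranges degenerate along a curved set, this contradicts
a version of Fefferman's argument \cite{fef} for the ball multiplier.

One difficulty is that $P_k$ has two homogeneities, the Euclidean one near the
identity and that of the group at infinity. We choose the oblique projection so
that it agrees with $P_k$ at high frequencies. The operator to be inverted then
involves only the second homogeneity.

\section{Preliminaries}

Throughout, $\GG$ is a connected and simply connected nilpotent Lie group of
dimension $N\geq2$, identified with its Lie algebra $\g$ by the exponential map.
We assume that $\GG$ is \textit{graded}. This means that for a basis
$X_1,\dots,X_N$ and some positive integers $w_j$ the maps
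$\delta_tX_j=t^{w_j}X_j$, $t>0$, are automorphisms. Put $Q=\sum w_j$ and fix a
homogeneous norm $|\cdot|$. The group is \textit{stratified} if
$V=\operatorname{span}\{X_j:w_j=1\}$ generates $\g$.

We regard $k$-forms as functions with values in $\Lambda^k=\Lambda^k\g_\CC^*$. If
$\theta^j$ is the dual basis, then
\[
d=d_0+d',\qquad d'=\sum_j\theta^j\wedge X_j,
\]
where $d_0$ is the differential of the Lie algebra. An element
$\theta\in\Lambda^k$ has \textit{weight} $w$ if $\delta_t^*\theta=t^w\theta$. The
operator $d_0$ preserves weights and $d'$ raises them. So the cohomology $H^k$ of
$d_0$ is graded by weight. We call $H^k$ \textit{pure} if only one weight occurs.

A two-step algebra $\g=V\oplus Z$ is of \textit{Heisenberg type} \cite{kaplan} if,
for some inner product, the maps defined on $V$ by
$\langle J_zv,v'\rangle=\langle z,[v,v']\rangle$ satisfy $J_z^2=-|z|^2I$. The
classification of Clifford modules gives the following list. For $\dim Z=1$ we
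get the real Heisenberg groups. For $\dim Z=2$ we get their complexifications, the
complex Heisenberg groups. For $\dim Z=3$ we get the groups $\GG_{a,b}$ with
\[
V=\mathbf H^a\oplus\mathbf H^b,\qquad Z=\operatorname{Im}\mathbf H,\qquad
J_z(v_+,v_-)=(zv_+,-zv_-),
\]
where $\mathbf H$ denotes the quaternions. Those with $ab=0$ are the quaternionic
Heisenberg groups.

\begin{definition}
We denote by $\K$ the class of left-invariant bounded operators on $L^2(\GG)$
whose convolution kernels are smooth off the origin and satisfy
\[
|\partial^\alpha K(x)|\leq C_\alpha|x|^{-Q-[\alpha]},\qquad
[\alpha]=\sum_j w_j\alpha_j.
\]
For an integer $m>-Q$, we denote by $\K^m$ the class of left-invariant operators
whose kernels are homogeneous distributions of degree $-Q-m$, smooth off the
origin. A matrix of operators belongs to one of these classes if its entries do.
\end{definition}

Given the size estimates, $L^2$-boundedness is equivalent to the usual
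cancellation condition. Thus $\K$ is the unital $*$-algebra of
Calder\'on--Zygmund convolution operators \cite{core}. Its elements are bounded on
$L^p$ for $1<p<\infty$, and $\K^0\subset\K$ \cite{fs}.

Composition with a homogeneous left-invariant differential operator of degree
$l$, on either side, maps $\K^m$ into $\K^{m+l}$. The elements of $\K^m$ preserve
the space of Schwartz functions with all moments zero, and are determined by their
action on it. On this space $\K^m\K^l\subset\K^{m+l}$ whenever $m+l>-Q$
\cite{cggp}. If $\GG$ is stratified and $\LL=-\sum_{w_j=1}X_j^2$, then
$\LL^{\pm1/2}\in\K^{\pm1}$ \cite{folland}.

\section{Hodge projections and Riesz transforms}\label{results}

Give $\GG$ any left-invariant Riemannian metric, and let $\Delta=dd^*+d^*d$. The
metric need not be related to the grading or to a structure of Heisenberg type.

There are no harmonic forms $\omega\neq0$ in $L^2$. Indeed, let $\tau_t$ be the
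flow of a nonzero central field. It consists of isometries, so
$\tau_t^*\omega-\omega$ is harmonic. By Cartan's formula it is also the
differential of an $L^2$ form. Hence $\tau_t^*\omega=\omega$ for all $t$, which
forces $\omega=0$. It follows that the closed $L^2$ forms are exactly the limits
of differentials of test forms.

\begin{definition}
The Hodge projection $P_k$ is the orthogonal projection of $L^2(\GG;\Lambda^k)$
onto the closed forms. The Riesz transform $R_k$ is the operator $d\Delta^{-1/2}$
on $k$-forms.
\end{definition}

In terms of the Hodge star we have
\begin{equation}\label{star}
P_k=R_{k-1}R_{k-1}^*,\qquad R_{k-1}^*=\pm\star R_{N-k}\star,\qquad
P_{N-k}=I-\star P_k\star^{-1}.
\end{equation}
Two known results stand behind what follows. We extend the first and use the
second.

\begin{theorem}[M\"uller--Peloso--Ricci \cite{mpr}]\label{old}
On the real Heisenberg group of dimension $2n+1$ with a left-invariant and
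$U(n)$-invariant metric, all $R_k$ are bounded on $L^p$, $1<p<\infty$.
\end{theorem}

\begin{theorem}[G{\l}owacki \cite{glo}]\label{glo}
If $T\in\K$ is invertible on $L^2(\GG)$, then $T^{-1}\in\K$.
\end{theorem}

Here is our main result.

\begin{theorem}\label{main}
Let $1<p<\infty$ and $p\ne2$.
\begin{enumerate}
\item[(a)] On the real, complex and quaternionic Heisenberg groups all $P_k$ are
bounded on $L^p$, for every left-invariant metric.
\item[(b)] Let $\GG=\mathbb S$ and $k=2$, or let $\GG=\GG_{a,b}$ with $ab\ne0$
and $k=2(a+b)$. Then the closed $k$-forms are not complemented in
$L^p(\GG;\Lambda^k)$. For every Riemannian metric which is bi-Lipschitz equivalent
to a left-invariant one, $P_k$ is unbounded on $L^p$, and so is at least one of
$R_{k-1}$ and $R_{N-k}$.
\end{enumerate}
\end{theorem}

The groups in (b) have rational structure constants, hence lattices. So (b)
applies to the universal cover of a compact nilmanifold of dimension seven,
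whatever metric the nilmanifold carries.

The proof goes through two general theorems.

\begin{theorem}\label{suff}
Let $\GG$ be graded, with any left-invariant metric, and let $1<p<\infty$. If
$H^k$ is pure, then $P_k$ is bounded on $L^p$. If $k<N$ and both $H^k$ and
$H^{k+1}$ are pure, then $R_k$ is bounded on $L^p$.
\end{theorem}

On the real Heisenberg group of dimension $2n+1$, the space $H^k$ has weight $k$
for $k\leq n$ and weight $k+1$ for $k>n$. Thus Theorem \ref{old} holds for all
left-invariant metrics. On a stratified group $H^1$ has weight one, and the
weights of $H^2$ are the degrees in a minimal set of defining relations. So $R_1$
and $P_2$ are bounded on all free nilpotent groups and on all quadratically
presented groups.

Now let $\GG$ be stratified. We identify $V^*$ with the real elements of weight
one in $\Lambda^1$, and put $d_\xi=d_0+i\xi\wedge$ for $\xi\in V^*$. For a fixed
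$k\geq1$, let $r_w(\xi)$ be the rank of the composition
\[
\Lambda^{k-1}\xrightarrow{\ d_\xi\ }\Lambda^k\longrightarrow
\Lambda^k/(\text{elements of weights}>w).
\]

\begin{theorem}\label{nec}
Let $\GG$ be stratified, $1<p<\infty$ and $p\ne2$. Suppose that a bounded
operator $\Pi$ on $L^p(\GG;\Lambda^k)$ satisfies
\begin{equation}\label{proj}
d\Pi=0,\qquad \Pi d=d
\end{equation}
on test forms. Then each set $\Sigma_{w,j}=\{\xi\in V^*:r_w(\xi)\leq j\}$ is a
finite union of linear subspaces.
\end{theorem}

For $k=w=2$ these sets are, up to the origin, the real points of the resonance
varieties studied in topology \cite{dps}. We do not claim that this necessary
condition is sufficient, and we do not classify all nilpotent groups.

\section{The Rumin complex}

We recall the construction of \cite{rumin}. Splitting the complex $(\Lambda,d_0)$
in each weight, choose weight-preserving chain maps $i_0:H\to\Lambda$ and
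$p_0:\Lambda\to H$ which induce the identity in cohomology, and a
weight-preserving map $b_0$ of degree $-1$, such that
\[
I-i_0p_0=d_0b_0+b_0d_0,\qquad b_0^2=0,\qquad b_0i_0=0,\qquad p_0b_0=0.
\]
Since $d'$ raises weights, $b_0d'$ and $d'b_0$ are nilpotent. Therefore
\[
\iota=(I+b_0d')^{-1}i_0,\quad \varpi=p_0(I+d'b_0)^{-1},\quad
B=(I+b_0d')^{-1}b_0,\quad d_c=p_0d'\iota
\]
are left-invariant differential operators. They satisfy the identities of the
homological perturbation lemma:
\begin{equation}\label{rumin}
\varpi\iota=I,\qquad d\iota=\iota d_c,\qquad \varpi d=d_c\varpi,\qquad
I-\iota\varpi=dB+Bd.
\end{equation}
The operator $d_c$ acts on $H$-valued functions and strictly raises weights, and
$d_c^2=0$.

Call a matrix of operators \textit{homogeneous} if each nonzero block from a
weight $w$ to a weight $w'$ lies in $\K^{w'-w}$. The operators in \eqref{rumin}
are homogeneous. Homotopies like the following one are obtained in \cite{pr} from
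hypoelliptic Laplacians. We give a direct construction.

\begin{lemma}\label{homotopy}
There is a homogeneous operator $h$ of degree $-1$ on $H$-valued functions such
that $d_ch+hd_c=I$ on test functions.
\end{lemma}

\begin{proof}
Let $\rho_y(x)=xy$, and take $\phi\in C_c^\infty(\GG)$ with integral one. Put
\[
M_t\omega=\int\phi(y)\,\rho_{\delta_ty}^*\omega\,dy,\qquad\text{so that}\qquad
M_t=\delta_{1/t}^*M_1\delta_t^*.
\]
At $t=1$ the velocity of the curve $t\mapsto x\,\delta_ty$ is the value of a
left-invariant field $Y_y$, which depends polynomially on $y$. By Cartan's
formula,
\[
-t\partial_tM_t=da_t+a_td,\qquad a_t=\delta_{1/t}^*a_1\delta_t^*,\qquad
a_1\omega=-\int\phi(y)\,\rho_y^*(Y_y\lrcorner\,\omega)\,dy.
\]
The blocks of $M_t$ and $a_t$ from weight $w$ to weight $w'$ have kernels of the
form $t^{w-w'-Q}\psi(\delta_{1/t}x)$ with $\psi\in C_c^\infty$. Always $w-w'<Q$,
because $N\geq2$. For a test form $\omega$ it follows that $M_t\omega\to0$ as
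$t\to\infty$. Clearly $M_t\omega\to\omega$ as $t\to0$.

Contraction lowers weights and the coadjoint action does not raise them. So the
blocks of $a_t$ vanish unless $w>w'$. Hence the kernel of
$a=\int_0^\infty a_t\,dt/t$ converges in $L^1_{\rm loc}$, the operator $a$ is
homogeneous, and $da+ad=I$. Take $h=\varpi a\iota$ and use \eqref{rumin}.
\end{proof}

\section{The class $\K$ and the operator $P_k$}

The first lemma is a standard property of inverse-closed Fr\'echet algebras; see
Gramsch \cite{gramsch}.

\begin{lemma}\label{matrix}
Let $T$ be a matrix over $\K$. If $T$ is invertible on $L^2$, then $T^{-1}\in\K$.
If $T$ has closed range, then its Moore--Penrose inverse $T^+$ belongs to $\K$.
\end{lemma}

\begin{proof}
As $T^{-1}=(T^*T)^{-1}T^*$, in the first claim we may assume that $T$ is positive.
Its first diagonal entry and the Schur complement of that entry are then positive
and invertible. The claim follows from Theorem \ref{glo} by induction on the size
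of the matrix.

The operator norm and the best constants $C_\alpha$ make $\K$ a Fr\'echet space.
Multiplication is continuous by the closed graph theorem. By the first claim the
invertible matrices of a given size form an open set, so inversion is continuous.
If $T$ has closed range, the projection $E$ onto $\ker T$ is the integral of the
resolvent of $T^*T$ over a small circle around zero. Hence $E\in\K$, and
$T^+=(T^*T+E)^{-1}T^*\in\K$.
\end{proof}

Call an operator \textit{local} if it is a left-invariant pseudodifferential
operator of order zero, in the ordinary sense, with compactly supported
convolution kernel. Local operators are bounded on $L^p$ for $1<p<\infty$. We use
the following consequence of finite propagation speed \cite{cgt},
\cite[Ch.~XII]{taylor}. If $F$ is an even symbol of order $m$ on $\RR$ and
$\widehat F$ has compact support, then $F(\sqrt\Delta)$ is a pseudodifferential
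operator of order $m$ with compactly supported convolution kernel.

\begin{theorem}\label{criterion}
Let $\Pi_c$ be a homogeneous operator on $H^k$-valued functions which has no
blocks lowering the weight. Suppose that $d_c\Pi_c=0$ and $\Pi_cd_c=d_c$. Then, for
every left-invariant metric, $P_k$ is the sum of a local operator and an element
of $\K$. In particular it is bounded on $L^p$, $1<p<\infty$.
\end{theorem}

\begin{proof}
Put $\Pi_0=dB+\iota\Pi_c\varpi$. By \eqref{rumin} we have $d\Pi_0=0$ and
\[
\Pi_0d=dBd+\iota\varpi d=d.
\]
Every entry of $\Pi_0$ lies in some $\K^m$ with $m\geq0$.

Choose a real even Schwartz function $F$ with $F(0)=1$ and $\widehat F$ compactly
supported. The operator $S=F(\sqrt\Delta)$ is self-adjoint, commutes with $d$ and
$P_k$, and has a kernel in $C_c^\infty$. In particular $S\in\K$. We claim that
$S\Pi_0S\in\K$. For the entries of $\Pi_0$ in $\K^0$ this is clear. If $m>0$, a
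smooth cut-off splits a kernel from $\K^m$ into a compactly supported distribution
and an integrable kernel from $\K$. Composition with $S$ turns the first part into
a $C_c^\infty$ kernel, and the claim follows.

The function $F_1(x)=(1-F(x)^2)/x^2$ is an even symbol of order $-2$ and is entire
of exponential type. Hence $P_k(I-S^2)=dd^*F_1(\sqrt\Delta)$ is local. It is also
self-adjoint. Define
\[
\Pi=P_k(I-S^2)+S\Pi_0S.
\]
This operator is bounded on $L^2$ and satisfies \eqref{proj}. By density it is a
projection onto the closed $L^2$ forms. Thus $P_k\Pi=\Pi$ and $\Pi P_k=P_k$, and
the adjoint of the second identity is $P_k\Pi^*=P_k$. We obtain the Kerzman--Stein
identity
\[
P_k(I+\Pi-\Pi^*)=\Pi.
\]
The local terms cancel in $\Pi-\Pi^*$, so this difference belongs to $\K$. It is
skew-adjoint, so $I+\Pi-\Pi^*$ is invertible on $L^2$. By Lemma \ref{matrix} the
inverse is in $\K$. Finally,
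\[
P_k=P_k(I-S^2)+S^2\Pi\,(I+\Pi-\Pi^*)^{-1}.
\]
Here $S^2\Pi\in\K$, because the product of $S^2$ and a local operator has a
$C_c^\infty$ kernel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{suff}]
If $H^k$ is pure, then $\Pi_c=d_ch$ has a single block, which preserves the
weight. So Theorem \ref{criterion} applies.

For $R_k$ we add one central variable to the group. First observe that
$H^{k+1}\ne0$ implies $d_c\neq0$ in degree $k$. Indeed, a nonzero constant
$c\in H^{k+1}$ satisfies $d_cc=0$. So $\iota c=d\alpha$ by the Poincar\'e lemma,
and $c=d_c\varpi\alpha$. Since $H^N\ne0$, all the spaces $H^k$, $0\le k\le N$, are
nonzero. As $d_c$ raises weights, the weight of $H^{k+1}$ exceeds that of $H^k$ by
an integer $s>0$.

Give $\GG\times\RR$ the product metric, and give the new variable $t$ the weight
$s$. The cohomology in degree $k+1$ is $H^{k+1}\oplus(dt\wedge H^k)$, which is
pure. By Theorem \ref{criterion}, the kernel $K$ of any block of the Hodge
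projection in this degree satisfies
\begin{equation}\label{product}
|\partial_x^\alpha K(x,t)|\leq C_\alpha(|x|+|t|^{1/s})^{-Q-s-[\alpha]}
\qquad\text{for large }|x|.
\end{equation}
Take the block from $dt\wedge\Lambda^k$ to $\Lambda^{k+1}$. It equals
$-\partial_t\,d(\Delta-\partial_t^2)^{-1}$, which is convolution in $t$ with
$\frac12\operatorname{sgn}(t)\,de^{-|t|\sqrt\Delta}$. By the spectral theorem
$R_k=\int_0^\infty de^{-t\sqrt\Delta}\,dt$, as a strongly convergent improper
integral. So for large $|x|$ the kernel of $R_k$ is $2\int_0^\infty K(x,t)\,dt$. By
\eqref{product}, its derivative of order $\alpha$ is $O(|x|^{-Q-[\alpha]})$.

It remains to treat bounded $x$. Start from a smooth even function on $\RR$ equal
to $1/|y|$ for $|y|\geq1$. Multiply its Fourier transform by an even cut-off equal
to one near zero. This changes the function by a Schwartz function; call the
result $F_2$. Then $dF_2(\sqrt\Delta)$ is local, and
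\[
R_k-dF_2(\sqrt\Delta)=R_k\big(I-\sqrt\Delta\,F_2(\sqrt\Delta)\big).
\]
The right side is bounded on $L^2$, and stays bounded after composition with
powers of $\Delta$ on both sides. So its kernel is smooth. For large $|x|$ it
agrees with the kernel of $R_k$. Hence the right side belongs to $\K$.
\end{proof}

\section{Horizontal forms}

Let $\g=V\oplus Z$ be stratified of step two. The space
$\Lambda^{i,j}=\Lambda^iV_\CC^*\otimes\Lambda^jZ_\CC^*$ has weight $i+2j$, and
$d_0$ maps it to $\Lambda^{i+2,j-1}$. Thus $H^k=\bigoplus_{i+j=k}H^{i,j}$. The part
of weight $k$ is
\[
A^k:=H^{k,0}=\Lambda^kV_\CC^*\big/\big(U\wedge\Lambda^{k-2}V_\CC^*\big),\qquad
U=d_0Z_\CC^*\subset\Lambda^2V_\CC^*.
\]

The groups $\mathbb S$ and $\GG_{a,b}$ have the following common structure:
\begin{equation}\label{tensor}
V_\CC^*=\CC^2\otimes W,\qquad U=S^2\CC^2\otimes\Omega.
\end{equation}
Here $W$ is a complex space of dimension $2n$ with a symplectic form $\sigma$, and
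$\Omega\in\Lambda^2W$ is the dual bivector. For
$\xi=e_1\otimes\xi_1+e_2\otimes\xi_2$ put $\mathfrak q(\xi)=\sigma(\xi_1,\xi_2)$.

For $\mathbb S$ we read \eqref{tensor}, with $n=1$, directly from the brackets, and
$\mathfrak q(\xi)=\xi(X_1)\xi(Y_2)-\xi(X_2)\xi(Y_1)$. For $\GG_{n,0}$ it is the usual
decomposition under $Sp(1)\times Sp(n)$ \cite{salamon}. There $\mathfrak q$ is a
nonzero multiple of the invariant form $|\xi|^2$. If $a+b=n$, multiplication of the
complexification of $\mathbf H^b$ by $\sqrt{-1}$ identifies the complexified
algebras of $\GG_{a,b}$ and $\GG_{n,0}$. So for $\GG_{a,b}$ the form $\mathfrak q$ is
a nonzero multiple of $|\xi_+|^2-|\xi_-|^2$.

\begin{lemma}\label{koszul}
Assume \eqref{tensor}. If $\mathfrak q(\xi)\ne0$, the complex $(A,\xi\wedge)$ is
exact. The map $\xi\wedge:A^{2n-1}\to A^{2n}$ is onto if and only if
$\mathfrak q(\xi)\ne0$.
\end{lemma}

\begin{proof}
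Let $Y$ be the variety of Lagrangian subspaces $\ell\subset W$. Let $\mathcal E$ be
the bundle over $Y$ with fibres $W/\ell$. Let $T^i\subset W^{\otimes i}$ be the span
of the tensors which have $\Omega$ in two of their slots.

By Weyl's construction \cite[\S17.3]{fh}, $W^{\otimes i}/T^i$ is the sum of the
spaces $W_\mu\otimes[\mu]$ over the partitions $\mu$ of $i$ with at most $n$ parts.
Here $W_\mu$ and $[\mu]$ are the irreducible representations of the symplectic and
the symmetric group. The bundle $\mathcal E^{\otimes i}$ is the sum of the bundles
$S_\mu\mathcal E\otimes[\mu]$ over the same partitions, where $S_\mu$ is the Schur
functor. By the Borel--Weil--Bott theorem \cite{bott}, $S_\mu\mathcal E$ has the
space of sections $W_\mu$ and no higher cohomology.

The natural map from $S_\mu W$ to these sections is nonzero, hence onto. The image
of $\Omega$ in $\Lambda^2(W/\ell)$ is zero. Comparing dimensions, we get
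$W^{\otimes i}/T^i=\Gamma(Y,\mathcal E^{\otimes i})$. Tensor this with
$(\CC^2)^{\otimes i}$ and antisymmetrize. The result is
\[
A^i=\Gamma\big(Y,\Lambda^i(\CC^2\otimes\mathcal E)\big),
\]
and these bundles have no higher cohomology.

The section $\xi$ of $\CC^2\otimes\mathcal E$ vanishes at $\ell$ exactly when
$\xi_1,\xi_2\in\ell$. If $\mathfrak q(\xi)\ne0$ it has no zeros, so its Koszul
complex is exact. A bounded exact complex of acyclic bundles has an exact complex
of sections. This proves the first claim. It also gives surjectivity, because
$A^{2n+1}=0$.

If $\mathfrak q(\xi)=0$, then $\xi$ vanishes at some $\ell$, and so do all elements
of $\xi\wedge A^{2n-1}$. But $A^{2n}$ maps onto the line
$\Lambda^{2n}(\CC^2\otimes W/\ell)$.
\end{proof}

\begin{lemma}\label{weights}
Let $\GG$ be a complex or quaternionic Heisenberg group with $\dim V=4n$.
\begin{enumerate}
\item[(a)] For $k\leq2n+1$, only the weights $k$ and $k+1$ can occur in $H^k$. The
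space $H^{2n+1}$ is pure.
\item[(b)] For real $\xi\ne0$, the complex $(A,\xi\wedge)$ is exact in all degrees
less than $2n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The space $U$ contains a symplectic form. By the Lefschetz lemma,
multiplication by this form is injective on $\Lambda^iV_\CC^*$ for $i<2n$, and its
image contains $\Lambda^{2n+1}V_\CC^*$. So $A^{2n+1}=0$, and it is enough to show
that $H^{i,j}=0$ for $j\geq2$ and $i<2n$. For $j=\dim Z$ this follows from the
injectivity.

The remaining case is $\dim Z=3$, $j=2$. Up to signs, $(\Lambda,d_0)$ is the cochain
complex of the abelian Lie algebra $U$ acting on $\Lambda V_\CC^*$ by
multiplication. The space $\Lambda^{i,2}$ consists of the $1$-cochains with values
of degree $i$. The operators from $U$ and their adjoints generate
$\mathfrak{so}(5,\CC)$ \cite{verb}. In it $U$ is the nilradical with the roots
$\epsilon_1$, $\epsilon_1\pm\epsilon_2$. A vector of degree $i$ has
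$\epsilon_1$-weight $(i-2n)/2$.

Consider an irreducible summand of $\Lambda V_\CC^*$ with highest weight $(x,y)$,
$x\geq y\geq0$. By Kostant's theorem \cite{kostant}, its first cohomology is
irreducible under the Levi factor. It is generated by a cocycle whose value has the
weight $(y,x)$, the reflection of $(x,y)$ in the root $\epsilon_1-\epsilon_2$. So it
lies in degree $i=2n+2y\geq2n$.

(b) The quaternionic case is contained in Lemma \ref{koszul}. In the complex case
$V_\CC^*=W\oplus\overline W$ with $\dim W=2n$, and $U$ is spanned by a nondegenerate
$\Omega\in\Lambda^2W$ and its conjugate. We have $\xi=\zeta+\bar\zeta$ with
$0\ne\zeta\in W$. Our complex is the tensor product of
$(\Lambda W/(\Omega),\zeta\wedge)$ and its conjugate. By the K\"unneth formula it
suffices to show that the first factor is exact in degrees less than $n$.

Let $\zeta\wedge\alpha=\Omega\wedge\beta$ with $\deg\alpha<n$. Then
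$\Omega\wedge\zeta\wedge\beta=0$, so $\zeta\wedge\beta=0$ by the Lefschetz lemma.
Write $\beta=\zeta\wedge\gamma$. Then $\zeta\wedge(\alpha-\Omega\wedge\gamma)=0$, so
$\alpha-\Omega\wedge\gamma$ is a multiple of $\zeta$.
\end{proof}

\section{Schr\"odinger representations}

In this section $\GG$ is as in Lemma \ref{weights}. We use the inner product of
Heisenberg type to define $\LL$ and the norms on $A^k$. Let $\pr$ be the projection
of $H^k$ onto $A^k$ along the higher weights. Let $D=\sum_{w_j=1}\theta^j\wedge X_j$,
acting on $A$-valued functions. Since $d_c$ raises weights, its definition gives
\begin{equation}\label{horizontal}
\pr d_c=D\pr.
\end{equation}
In particular $D^2=0$.

\begin{lemma}\label{relative}
Let $1\leq k\leq2n$. There is an operator $J\in\K^{-1}$, from $A^k$-valued to
$A^{k-1}$-valued functions, such that $DJD=D$.
\end{lemma}

\begin{proof}
Let $T=D\LL^{-1/2}\in\K^0$, acting on $L^2(\GG;A^{k-1})$. We show that $T$ has
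closed range. For $0\ne\la\in Z^*$ let $\pi^\la$ be the Schr\"odinger representation
on $L^2(\RR^{2n})$. Write $D_\la$ and $\LL_\la$ for the images of $D$ and $\LL$. By
the Plancherel theorem, $T$ is a direct integral of multiples of the operators
$T_\la=D_\la\LL_\la^{-1/2}$.

Fix $\la$. The symbols of the operators $\pi^\la(X_j)$, $w_j=1$, identify the phase
space with $V^*$, and the symbol of $D_\la$ is $i\xi\wedge$. By Lemma
\ref{weights}(b), the system $\Box=D_\la^*D_\la+D_\la D_\la^*$ in degree $k-1$ has a
positive definite principal symbol for $\xi\ne0$. So it is globally elliptic
\cite[Ch.~IV]{shubin}. Its spectrum is discrete, its kernel consists of Schwartz
functions, and its partial inverse $G$ preserves the Schwartz space. Moreover
\[
\Vert\LL_\la^{1/2}u\Vert^2\leq C^2\langle\Box u,u\rangle
\qquad\text{for Schwartz functions }u\perp\ker\Box.
\]
Given any Schwartz function $u$, put $u'=D_\la^*D_\la Gu$. Then $D_\la u'=D_\la u$,
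$D_\la^*u'=0$ and $u'\perp\ker\Box$. Hence
$\Vert\LL_\la^{1/2}u'\Vert\leq C\Vert D_\la u\Vert$. By density,
\[
\operatorname{dist}(f,\ker T_\la)\leq C\Vert T_\la f\Vert
\qquad\text{for all }f\in L^2.
\]

The constant can be taken independent of $\la$. Indeed, $T$ commutes with the
dilations and the orthogonal automorphisms, and these act transitively on
$Z^*\setminus\{0\}$. So all $T_\la$ are unitarily equivalent. Thus the spectrum of
$T^*T$ misses an interval $(0,c)$, and $T$ has closed range.

By Lemma \ref{matrix}, $T^+\in\K$. It commutes with dilations, so $T^+\in\K^0$. For
$J=\LL^{-1/2}T^+$ we get $DJD=TT^+T\LL^{1/2}=D$.
\end{proof}

\begin{theorem}\label{quat}
On a complex or quaternionic Heisenberg group with any left-invariant metric, all
$P_k$ are bounded on $L^p$, $1<p<\infty$.
\end{theorem}

\begin{proof}
As $N\leq4n+3$, by \eqref{star} we may assume that $k\leq2n+1$. The spaces $H^0$ and
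$H^{2n+1}$ are pure, so let $1\leq k\leq2n$. Put
\[
\Pi_c=d_c\big(h+J\pr(I-d_ch)\big).
\]
All the compositions involved have order at least $-2>-Q$. So $\Pi_c$ is a
well-defined homogeneous operator. Clearly $d_c\Pi_c=0$. Also $\Pi_cd_c=d_c$, because
$d_chd_c=d_c$. By \eqref{horizontal} and Lemma \ref{relative},
\[
\pr\Pi_c=D\pr h+DJ\pr-DJD\pr h=DJ\pr.
\]
So the block of $\Pi_c$ from weight $k+1$ to weight $k$ is zero. By Lemma
\ref{weights}(a) there are no other weights, and Theorem \ref{criterion} applies.
\end{proof}

\section{One-dimensional representations}

In this section we assume the hypotheses of Theorem \ref{nec}. They do not depend
on the left-invariant metric, so we take the basis $X_j$ to be orthonormal. Then
elements of different weights are orthogonal.

For $\xi\ne0$ the complex $(\Lambda,d_\xi)$ is exact. To see this, take $X$ with
$\xi(X)=1$. The anticommutator of $d_\xi$ with the contraction by $X$ is $iI$ plus a
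nilpotent operator, so it is invertible. Therefore
\[
E(\xi)=d_\xi\Lambda^{k-1}=\Lambda^k\cap\ker d_\xi
\]
has constant dimension $r=\binom{N-1}{k-1}$. The orthogonal projection $m(\xi)$ onto
$E(\xi)$ is continuous for $\xi\ne0$.

\begin{lemma}\label{transfer}
There is $q\in(1,2)$ such that $m$ is a Fourier multiplier of $L^q(V;\Lambda^k)$.
\end{lemma}

\begin{proof}
Write $x=(v,z)$ with $v\in V$ and $z\in[\g,\g]$, and let $Q'=Q-\dim V$. Take a real
$\chi\in C_c^\infty([\g,\g])$ with $\int\chi^2=1$, and put
$\chi_R(z)=\chi(\delta_{1/R}z)$. The formula
\[
\langle\Pi_Rf,g\rangle=R^{-Q'}\langle\Pi(f\chi_R),g\chi_R\rangle
\]
defines uniformly bounded operators on $L^p(V;\Lambda^k)$. Let $\overline\Pi$ be a
weak limit point of $\Pi_R$ as $R\to\infty$.

Let $\bar d$ be the operator on $V$ with symbol $d_\xi$. For bounded $v$ we have
$X_j\chi_R=O(R^{-1})$. Hence, for test functions $\alpha,\beta$ on $V$,
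\begin{align*}
\Vert d(\alpha\chi_R)-(\bar d\alpha)\chi_R\Vert_p&=O(R^{Q'/p-1}),\\
\Vert d^*(\beta\chi_R)-(\bar d^*\beta)\chi_R\Vert_{p'}&=O(R^{Q'/p'-1}).
\end{align*}
So \eqref{proj} gives $\overline\Pi\,\bar d=\bar d$ and $\bar d\,\overline\Pi=0$.

Now we average, as in Rosenthal \cite{ros}. Take the means of the translates of
$\overline\Pi$ over large cubes, and then a weak limit point. This operator
satisfies the same two identities and commutes with translations. Its multiplier
$M(\xi)$ is therefore a projection onto $E(\xi)$ for almost every $\xi$.

As before, $m=M\Theta^{-1}$ with $\Theta=I+M-M^*$. The entries of $M$ and their
conjugates are multipliers of both $L^p$ and $L^{p'}$. We have
$I\leq\Theta^*\Theta\leq CI$, so the multiplier $I-C^{-1}\Theta^*\Theta$ has norm less
than one on $L^2$. By the Riesz--Thorin theorem the same is true on $L^q$ for some
$q<2$. The Neumann series shows that $\Theta^{-1}=(\Theta^*\Theta)^{-1}\Theta^*$ is a
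multiplier of $L^q$.
\end{proof}

\begin{definition}
A family of bounded functions on a Euclidean space is \textit{admissible} if the
multiplier operators $T_j$ of any finitely many of its members satisfy
\[
\Big\Vert\Big(\sum_j|T_jf_j|^2\Big)^{1/2}\Big\Vert_q\leq
C\Big\Vert\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\Vert_q,\qquad f_j\in L^2\cap L^q,
\]
with a fixed constant $C$.
\end{definition}

The translates of one $L^q$ multiplier form an admissible family, with $C$
controlled by its norm. This follows from the Marcinkiewicz--Zygmund theorem by
modulating the $f_j$, as in Meyer's lemma in \cite{fef}. The inequality and its
constant survive a common invertible affine change of variables. By Plancherel's
theorem and Fatou's lemma they also survive bounded almost everywhere limits.

\begin{lemma}\label{blowup}
Suppose that $\Sigma=\Sigma_{w,j}$ is not a finite union of linear subspaces. Then
there is a nonconstant bounded rational function $\kappa$ on $\RR$ such that the
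family $\{\kappa(\eta_2-\theta\eta_1):\theta\in\RR\}$ is admissible on $\RR^2$.
\end{lemma}

\begin{proof}
\textit{Step 1: a curved arc.} We have $\delta_t^*d_\xi=d_{t\xi}\delta_t^*$. So
$\Sigma$ is a real algebraic cone, and together with an affine subspace it contains
its linear span. The set $\Sigma\setminus\{0\}$ is a finite union of connected
analytic submanifolds. By assumption, the affine hull $L$ of one of them is not
contained in $\Sigma$.

Every coordinate patch of this submanifold has affine hull $L$. Joining finitely
many points of a patch, we find an analytic arc $\gamma(s)$ in
$\Sigma\setminus\{0\}$ with affine hull $L$. Each subarc has the same hull. At each
point the derivatives of $\gamma$ span the vector space $L_0$ parallel to $L$.

\textit{Step 2: a scalar multiplier.} After shortening the arc, we can choose
$u_1,\dots,u_r\in\Lambda^{k-1}$ such that the polynomial map
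\[
v:L\to{\textstyle\bigwedge^r}(\Lambda^k),\qquad
v(\xi)=d_\xi u_1\wedge\dots\wedge d_\xi u_r,
\]
has no zeros on $\gamma$. The product here is that of the exterior algebra of the
vector space $\Lambda^k$. Decompose $v=\sum_\nu v_\nu$ according to weight, omitting
the terms which vanish identically. Let $\nu_0$ be the least weight that occurs.

The space $E(\xi)$ has a basis whose components of lowest weight are linearly
independent. Exactly $r_l(\xi)-r_{l-1}(\xi)$ of these components have weight $l$. So
if $\xi\ne0$ and $v(\xi)\ne0$, the least $\nu$ with $v_\nu(\xi)\ne0$ is
\[
\sum_{l\leq Q}l\big(r_l(\xi)-r_{l-1}(\xi)\big)=Qr-\sum_{l<Q}r_l(\xi).
\]
At a generic point of $L$ all the ranks attain their maxima over $L$. On $\gamma$
the rank $r_w$ does not, because $L\not\subset\Sigma$. Hence $v_{\nu_0}=0$ on
$\gamma$.

Since $E(t\xi)=\delta_t^*E(\xi)$, the $r$-th exterior power of $m(t\xi)$ is the
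orthogonal projection onto the line through $\sum_\nu t^\nu v_\nu(\xi)$. The trace of
its diagonal block of weight $\nu_0$ is
\[
a_t(\xi)=\frac{|v_{\nu_0}(\xi)|^2}{\sum_\nu t^{2(\nu-\nu_0)}|v_\nu(\xi)|^2}.
\]
Thus $a_t$ is the restriction to $L$ of a fixed polynomial in the entries of
$m(t\xi)$, and these entries are continuous off the origin. By Lemma \ref{transfer}
and de Leeuw's restriction theorem \cite{leeuw}, the functions $a_t$ are $L^q$
multipliers on $L$, uniformly in $t>0$.

\textit{Step 3: first rescaling.} Shorten the arc so that each $v_\nu$ vanishes to
the same order $o_\nu$ at all its points. Let $v_\nu^s(\eta)$, $\eta\in L_0$, be the
Taylor term of degree $o_\nu$ at $\gamma(s)$. The derivatives of $v_\nu$ of order
$o_\nu-1$ vanish along $\gamma$. Differentiating them in $s$, we see that $v_\nu^s$ is
invariant under translations in the direction $\gamma'(s)$. This is trivially true
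also when $o_\nu=0$.

We have $o_{\nu_0}\geq1$, and $o_\nu=0$ for some $\nu$. Hence
\[
\beta=\max_{\nu>\nu_0}\frac{o_{\nu_0}-o_\nu}{\nu-\nu_0}>0.
\]
Let $\mathcal N$ be the set of those $\nu$ for which the maximum is attained. For
almost every $\eta$,
\[
\lim_{\e\to0^+}a_{\e^\beta}(\gamma(s)+\e\eta)=\mu_s(\eta):=
\frac{|v_{\nu_0}^s(\eta)|^2}
{|v_{\nu_0}^s(\eta)|^2+\sum_{\nu\in\mathcal N}|v_\nu^s(\eta)|^2}.
\]
The scale does not depend on $s$, so the family $\{\mu_s\}$ is admissible. No $\mu_s$
is constant. Indeed, $o_\nu<o_{\nu_0}$ for $\nu\in\mathcal N$, so along a generic ray
$\mu_s$ passes from $0$ to $1$.

\textit{Step 4: second rescaling.} Let $F_s=\{e\in L_0:\partial_e\mu_s=0\}$. This is
a proper subspace of $L_0$ which contains $\gamma'(s)$. By Step 1 there is an
$l\geq1$ such that $e=\gamma^{(l)}$ satisfies $e(s)\in F_s$ for all $s$, while
$e'(s)\notin F_s$ for some $s$. The last condition is open, so it holds at a point
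$s_0$ with $e(s_0)\ne0$. The vectors $e(s_0)$ and $e'(s_0)$ are then independent. We
take them as the first two basis vectors of $L_0$, and write
$\eta=(\eta_1,\eta_2,\eta'')$.

Since $\partial_2\mu_{s_0}\not\equiv0$, we can choose $c$ and $c''$ so that
$\kappa(\tau)=\mu_{s_0}(c,\tau,c'')$ is nonconstant and its denominator is not
identically zero. Put $s=s_0+\e\theta$. The invariance of $\mu_s$ along $e(s)$ gives
\[
\mu_s\Big(c+\frac{\eta_1}{\e},\eta_2,c''+\e\eta''\Big)
=\mu_s\Big((c,\eta_2,c''+\e\eta'')+\eta_1\frac{e(s_0)-e(s)}{\e}\Big).
\]
As $\e\to0$, the right side tends to $\kappa(\eta_2-\theta\eta_1)$ almost everywhere.
The change of variables on the left does not depend on $\theta$. So the limits form
an admissible family on $L_0$. Testing on product functions removes the variable
$\eta''$.
\end{proof}

\section{Besicovitch sets and the main result}

The last lemma is Fefferman's argument \cite{fef}, with a general multiplier in
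place of the indicator of a half-line. The Besicovitch set is written down as in
Keich \cite{keich}.

\begin{lemma}\label{kakeya}
Let $1<q<2$, and let $\kappa\in L^\infty(\RR)$ be nonconstant. Then the family
$\{\kappa(\eta_2-\theta\eta_1):\theta\in\RR\}$ is not admissible.
\end{lemma}

\begin{proof}
Let $T$ be the operator on $\RR$ with multiplier $\kappa$, and let $T_\theta$ be the
operators of the family. Then
\[
T_\theta\big(g(x_1+\theta x_2)\phi(x_2)\big)=g(x_1+\theta x_2)\,T\phi(x_2).
\]
The kernel of $T$ is not supported at the origin, since $\kappa$ is not a polynomial.
So there are compact intervals $I$ and $I'$ at a distance $c>0$, and a function
$\phi\in C_c^\infty(I)$, such that $|T\phi|\geq1$ on $I'$.

Divide $I$ into $M$ equal intervals $I_1,\dots,I_M$, numbered towards $I'$, with
midpoints $\tau_i$. For $\sigma\in\{0,1\}^M$ define
\[
\ell_\sigma(y)=\sum_{i=1}^M2^{-i}\sigma_i(y-\tau_i),\qquad
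S_\sigma=\{x:0<x_1-\ell_\sigma(x_2)<c2^{-M}\}.
\]
Put $f_\sigma=1_{S_\sigma}\phi(x_2)$ and $\theta_\sigma=-\sum_i2^{-i}\sigma_i$. Then
$T_{\theta_\sigma}f_\sigma=1_{S_\sigma}T\phi(x_2)$.

Let $y\in I'$. The numbers $|y-\tau_i|$ decrease with $i$ and are at least $c$. If
$\sigma$ and $\sigma'$ first differ at the index $i$, then
\[
|\ell_\sigma(y)-\ell_{\sigma'}(y)|\geq
|y-\tau_i|\Big(2^{-i}-\sum_{i<l\leq M}2^{-l}\Big)\geq c2^{-M}.
\]
So the strips are disjoint over $I'$, and
\begin{equation}\label{lower}
\Big\Vert\Big(\sum_\sigma|T_{\theta_\sigma}f_\sigma|^2\Big)^{1/2}\Big\Vert_q
\geq(c|I'|)^{1/q}.
\end{equation}

Now let $y\in I_i$. The terms of $\ell_\sigma(y)$ with indices $l\geq i$ have total
modulus at most
\[
\sum_{l\geq i}2^{-l}(l-i+1)|I|/M\leq4\cdot2^{-i}|I|/M.
\]
The sum of the other terms takes at most $2^{i-1}$ values. Hence the section of
$\bigcup S_\sigma$ at height $y$ has length at most $4|I|/M+c2^{i-1-M}$. Integrating in
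$y$, we see that all $f_\sigma$ are supported in one set of area $O(1/M)$. Also
$\sum_\sigma\Vert f_\sigma\Vert_2^2=c\Vert\phi\Vert_2^2$. By H\"older's inequality,
\[
\Big\Vert\Big(\sum_\sigma|f_\sigma|^2\Big)^{1/2}\Big\Vert_q=O(M^{1/2-1/q}).
\]
This tends to zero as $M\to\infty$. In view of \eqref{lower}, the family is not
admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nec}]
If some $\Sigma_{w,j}$ were not a finite union of linear subspaces, Lemma
\ref{blowup} would contradict Lemma \ref{kakeya}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (a) follows from Theorem \ref{suff} in the real case, and from Theorem
\ref{quat} in the other two.

In part (b) we have \eqref{tensor} and $k=2n$. The projection of
$d_\xi\Lambda^{k-1}$ to the elements of weight $k$ is
\[
U\wedge\Lambda^{k-2}V_\CC^*+\xi\wedge\Lambda^{k-1}V_\CC^*.
\]
Take $j=\dim\Lambda^kV_\CC^*-1$. By Lemma \ref{koszul},
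\[
\Sigma_{k,j}=\{\xi\in V^*:\mathfrak q(\xi)=0\}.
\]
This is the null cone of a nondegenerate real quadratic form, of signature $(2,2)$
for $\mathbb S$ and $(4a,4b)$ for $\GG_{a,b}$. It has codimension one and contains no
hyperplane. So it is not a finite union of linear subspaces.

By Theorem \ref{nec}, no bounded operator on $L^p(\GG;\Lambda^k)$ satisfies
\eqref{proj}. In particular there is no bounded projection onto the closed forms.

A bi-Lipschitz change of metric replaces the $L^p$ and $L^2$ norms by equivalent
ones. The Hodge projection of the new metric still satisfies \eqref{proj}, so it is
unbounded on $L^p$. The new metric is complete and again has no harmonic forms in
$L^2$, so \eqref{star} holds for it. Hence $R_{k-1}$ and $R_{N-k}$ cannot both be
bounded on $L^p$.
\end{proof}

\end{document}
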